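\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\begin{document}

\title[Minimal hypersurfaces of large volume]{Embedded minimal hypersurfaces of fixed topology and large volume in round spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, for every $n \geq 4$, the round sphere $S^{n+1}$ contains embedded minimal hypersurfaces which are diffeomorphic to $S^1 \times S^{n-1}$ and have arbitrarily large volume. Hence the area bound of H.I.~Choi and A.N.~Wang for embedded minimal surfaces of a given genus has no counterpart in any of these dimensions. The examples consist of many parallel copies of a Clifford hypersurface. These are held together by an attraction between Scherk towers that run in almost perpendicular directions.
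\end{abstract}
\maketitle

\section{Introduction}

In this paper, we study whether the topology of a closed embedded minimal hypersurface in a round sphere controls its volume.

In the three-sphere it does. H.I.~Choi and A.N.~Wang \cite{Choi-Wang} combined their lower bound for the first eigenvalue with an inequality of P.~Yang and S.-T.~Yau \cite{Yang-Yau} to show that an embedded minimal surface of genus $\gamma$ has area at most $8\pi(\gamma+1)$. This estimate extends to three-manifolds of positive Ricci curvature, and it underlies the compactness theorem of H.I.~Choi and R.~Schoen \cite{Choi-Schoen}. T.~Colding and W.~Minicozzi \cite{Colding-Minicozzi} showed that some assumption on the ambient metric is needed. D.~Wiygul \cite{Wiygul} found embedded minimal surfaces of arbitrarily large area in $S^3$ by stacking Clifford tori. Their genus is necessarily large.

In higher dimensions, smooth compactness fails. W.-Y.~Hsiang \cite{Hsiang1, Hsiang2} constructed infinite families of embedded minimal hypersurfaces with a fixed topology. His method produces sequences that converge to a singular minimal hypersurface and have bounded volume. The same is true of the minimal hyperspheres of large Morse index found by A.~Carlotto \cite{Carlotto} in nearly round metrics. Many further topological types have been realized recently; see e.g. \cite{Carlotto-Schulz, Firester-Tsiamis, Kapouleas-Zou, Wang}. These works leave open whether the volume bound itself survives in higher dimensions. Our main result is that it fails in $S^{n+1}$ for every $n \geq 4$.

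\begin{theorem}
\label{thm1}
Let $n \geq 4$. The unit sphere $S^{n+1}$ contains smooth embedded minimal hypersurfaces which are diffeomorphic to $S^1 \times S^{n-1}$ and have arbitrarily large volume.
\end{theorem}

In particular, the density of a minimal hypercone in $\mathbb{R}^{n+2}$ with an isolated singularity is not bounded in terms of the diffeomorphism type of its link. We do not know whether $S^1 \times S^{n-1}$ can be replaced by $S^n$ in Theorem \ref{thm1}.

Theorem \ref{thm1} is a consequence of a more precise statement. Let
\[C = S^3\big(\sqrt{3/n}\big) \times S^{n-3}\big(\sqrt{(n-3)/n}\big) \subset S^{n+1}\]
be the minimal Clifford hypersurface with a three-dimensional factor.

\begin{theorem}
\label{thm2}
Let $n \geq 4$. There is a closed embedded minimal hypersurface $B \subset S^{n+1}$ with the following property. For every integer $N \geq 2$, there is a sequence of embedded minimal hypersurfaces diffeomorphic to $S^1 \times S^{n-1}$ that converges to $B + N \, C$ in the sense of varifolds.
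\end{theorem}

The hypersurface $B$ is of the kind considered by Hsiang, and it crosses $C$ along a copy of $\mathbb{T}^2 \times S^{n-3}$. We take $N$ copies of $C$ at heights $\varepsilon h_1 < \dots < \varepsilon h_N$. Following N.~Kapouleas \cite{Kapouleas} and M.~Traizet \cite{Traizet}, we replace each crossing with $B$ by a Scherk tower of size $\varepsilon$. The necks of each tower follow a long closed curve in $\mathbb{T}^2$. (Circle actions with such orbits on $S^4$ are used in \cite{Wang}.) If all the towers followed the same curve, the topology would depend on $N$. We alternate between two almost perpendicular curves, and we show that the topology is then independent of $N$.

Since $C$ is unstable, the sheets tend to move apart. This has to be balanced by an attraction, as in the work of M.~del Pino, M.~Kowalczyk, J.~Wei, and J.~Yang \cite{DKWY} on the Allen-Cahn equation. In our setting, the leading interaction between neighboring towers averages to zero. The attraction arises at the next order, when one tower responds to the tail of its neighbor. We determine its sign by choosing the ratio $k$ of the two periods close to a resonance with the unstable mode of the tower.

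To carry this out, we use the variational form of the Lyapunov-Schmidt reduction, as in \cite{Brendle-Eichmair, Pacard-Xu}. It leads to a function $F$ of $h = (h_1,\dots,h_N)$ whose critical points correspond to minimal hypersurfaces. Up to a constant and a small error,
\[F(h) = - b \, \varepsilon \, |h|^2 - I(h),\]
where $b>0$ and $I(h)$ is comparable to $\sum_i e^{-2k(h_{i+1}-h_i)}$. It follows that $F$ has an interior maximum.

Throughout, $c$ and $K$ denote positive constants that may change from line to line.

\section{Invariant minimal hypersurfaces}

We write the points of $S^{n+1} \subset \mathbb{C} \times \mathbb{C} \times \mathbb{R}^{n-2}$ as
\[(z_1,z_2,z_3) = (\sin r \cos s \, e^{i\theta_1}, \, \sin r \sin s \, e^{i\theta_2}, \, \cos r \, \hat z),\]
where $r,s \in [0,\pi/2]$, $(\theta_1,\theta_2) \in \mathbb{T}^2$, and $\hat z \in S^{n-3}$. Let $G$ be the group generated by $\mathbb{T}^2 \times O(n-2)$ and the conjugation $(\theta_1,\theta_2) \mapsto (-\theta_1,-\theta_2)$. The orbit space has the metric $dr^2 + \sin^2 r \, ds^2$, and the volume of an orbit is proportional to $\sin^2 r \cos^{n-3} r \sin 2s$. A curve in the orbit space which makes the angle $\vartheta$ with $\partial_r$ therefore generates a minimal hypersurface if and only if, in a suitable parametrization,
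\begin{equation}
\label{ode}
r' = \sin r \cos\vartheta, \qquad s' = \sin\vartheta, \qquad \vartheta' = 2 \cot 2s \, \cos\vartheta - d(r) \sin\vartheta,
\end{equation}
where $d(r) = 3\cos r - (n-3) \sin r \tan r$; cf. \cite{Hsiang-Lawson}. Note that $C = \{r=r_0\}$, where $\sin^2 r_0 = 3/n$, and that $d>0$ for $r<r_0$.

We recall that exactly one solution leaves a given interior point of an edge of the orbit space orthogonally. It generates a smooth hypersurface, and it depends smoothly on the initial point and on parameters in the equation; cf. \cite{Hsiang-Hsiang}.

For a minimal hypersurface $\Sigma \subset S^{n+1}$, we put $Q_\Sigma(f) = \int_\Sigma (|\nabla f|^2 - (|A|^2+n) f^2)$. The following construction uses Hsiang's method \cite{Hsiang1, Hsiang2}. We give the proof because we need nondegeneracy.

\begin{proposition}
\label{spine}
There is a closed embedded $G$-invariant minimal hypersurface $B$ with the following properties:
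\begin{itemize}
\item $B$ meets $C$ transversally in a single orbit $\Theta = \{r=r_0, \, s=s_0\}$. We can take $s_0$ arbitrarily close to $\pi/4$ and the angle of intersection arbitrarily close to $\pi/2$.
\item The parts $B_- = B \cap \{r \leq r_0\}$ and $B_+ = B \cap \{r \geq r_0\}$ are generated by arcs that end in the interior of the edges $\{s=0\}$ and $\{r=\pi/2\}$, respectively.
\item $B$ has no nonzero $G$-invariant Jacobi field.
\end{itemize}
\end{proposition}

\textbf{Proof.}
Consider the solution that leaves the edge $\{s=0\}$ at $r=\lambda$, where $\lambda>0$ is small. By (\ref{ode}),
\begin{equation}
\label{monotone}
(\sin 2s \, \cos\vartheta)' = d(r) \sin 2s \, \sin^2\vartheta.
\end{equation}
Hence $\sin 2s \cos\vartheta$ is positive and increasing as long as $r \leq r_0$, and the solution is a graph over $\lambda \leq r \leq r_0$. We view $X_\lambda = (s-\pi/4,\vartheta)$ as a function of $r$ and put $Z_\lambda = \lambda \, \partial_\lambda X_\lambda$.

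After dilation by $\lambda^{-1}$, the equation depends smoothly on $\lambda^2$. For $\lambda=0$, the pair $(s,\vartheta)$ solves the last two equations in (\ref{ode}) with $d=3$, a system studied in \cite{Alencar}. By (\ref{monotone}), this solution tends to $(\pi/4,0)$. Given a small number $\delta>0$, we can thus fix $\Lambda$ such that $0 < |X_\lambda| \leq \delta$ on $[\Lambda\lambda,r_0]$ for all small $\lambda$.

In the variable $t = \log\tan(r/2)$, both $X_\lambda$ and $Z_\lambda$ satisfy on this interval an equation of the form
\[\frac{dW}{dt} = \big( T(r) + O(|X_\lambda|^2) \big) W, \qquad T(r) = \begin{pmatrix} 0 & 1 \\ -4 & -d(r) \end{pmatrix}.\]
The eigenvalues of $T(0)$ are $(-3 \pm i\sqrt{7})/2$, and $T(r)-T(0) = O(r^2)$ is integrable in $t$. Consequently, the propagator $\Psi$ of $dW/dt = TW$ from $t'$ to $t$ satisfies $|\Psi^{\pm 1}| \leq K e^{\mp 3(t-t')/2}$, with $K$ independent of $\delta$ and $\lambda$. Variation of constants gives $\int |X_\lambda|^2 \, dt = O(\delta^2)$ and
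\[W(r_0) = \Psi \big( W(\Lambda\lambda) + O(\delta^2 |W(\Lambda\lambda)|) \big) \quad \text{for } W = X_\lambda, Z_\lambda.\]
At $r=\Lambda\lambda$, scaling shows that $Z_\lambda = -T(0) X_\lambda + O(\delta^2 |X_\lambda|)$ if $\lambda$ is small. The matrix $T(0)$ has no real eigenvector, and $\Psi$ has bounded distortion. If $\delta$ is small, it follows that $X_\lambda(r_0)$ and $Z_\lambda(r_0)$ have comparable length, and that the angle between them stays away from $0$ and $\pi$. Hence the curve $\lambda \mapsto X_\lambda(r_0)$ spirals into the origin as $\lambda \to 0$, and it crosses the rays from the origin at angles that are bounded below.

Next, consider the solution that leaves the edge $\{r=\pi/2\}$ at $s=\pi/4+\eta$. For $\eta=0$, this is the line $s=\pi/4$. For small $\eta$, it is a graph over $r_0 \leq r \leq \pi/2$. Its data at $r_0$ trace out a smooth curve through the origin. This curve is regular, since a nonzero solution of the linearized equation has nonzero Cauchy data. It therefore meets the spiral transversally at points arbitrarily close to the origin.

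Each such point gives a hypersurface $B$ with the first two properties. A smooth invariant Jacobi field on $B_\pm$ is a multiple of the field obtained by varying $\eta$ or $\lambda$. By transversality, the Cauchy data of these two fields along $\Theta$ are linearly independent. This proves the third property. \\

The orbit $\Theta$ divides $C$ into $C_- = C \cap \{s \leq s_0\}$ and $C_+ = C \cap \{s \geq s_0\}$.

\begin{lemma}
\label{sheet}
If $s_0$ is close to $\pi/4$, there is a continuous $G$-invariant function $P \geq 1$ on $C$ which equals $1$ on $\Theta$ and is a Jacobi field on $C_-$ and on $C_+$. In particular, $C_\pm$ are strictly stable. Moreover, $Q_C(P)<0$.
\end{lemma}

\textbf{Proof.}
The Jacobi operator of $C$ is $\Delta + 2n$. In the variable $t = \sin^2 s$, the Jacobi equation becomes $(t(1-t) f')' + \frac{3}{2} f = 0$. The solution $f = \sum_j f_j t^j$ with $f_0=1$ satisfies $(j+1)^2 f_{j+1} = (j(j+1)-\frac{3}{2}) f_j$. Thus $f_1 = -\frac{3}{2}$ and $-\frac{3}{16} \leq f_j < 0$ for $j \geq 2$. It follows that $f'<0$ and $f(\frac{1}{2}) \geq \frac{5}{32}$.

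We define $P = f(\sin^2 s)/f(\sin^2 s_0)$ on $C_-$ and $P = f(\cos^2 s)/f(\cos^2 s_0)$ on $C_+$. The inward normal derivative of $P$ is positive on both sides of $\Theta$. Integration by parts gives $Q_C(P)<0$.

\section{Scherk towers}

We equip $\mathbb{R}^2 \times (\mathbb{R}/2\pi\mathbb{Z})$ with the metric $dx^2+dy^2+d\psi^2$. Given a small number $\mu$, let $\mathscr{S}$ be the Scherk tower whose four wings are parallel to the planes $\{x=0\}$ and $\{y=\mu x\}$. Up to a rotation in the $(x,y)$-plane, it is the minimal surface
\[\cos^2\tau \, \cosh(x/\cos\tau) - \sin^2\tau \, \cosh(y/\sin\tau) = \cos\psi\]
for some $\tau$ near $\pi/4$. For $\mu=0$, we have $\mathscr{S} = \{\sinh x \, \sinh y = \cos\psi\}$. The following facts are classical; see e.g. \cite{Kapouleas}.
\begin{itemize}
\item $\mathscr{S}$ is invariant under $\psi \mapsto -\psi$ and under the point reflection $(x,y) \mapsto (-x,-y)$.
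\item The Gauss map $\nu = (\nu_x,\nu_y,\nu_\psi)$ is a diffeomorphism onto $S^2$ minus four points. It pulls back the round metric to $\frac{1}{2}|A|^2$ times the metric of $\mathscr{S}$.
\item The upper wing is a graph $x = m + \omega(y,\psi)$, where $m$ is a constant and
\begin{equation}
\label{wave}
\omega(y,\psi) = c_0 \, e^{-y} \cos\psi + O(e^{-2y}), \qquad c_0 \neq 0,
\end{equation}
with corresponding estimates for all derivatives. The lower wing is its image under the point reflection. The two lateral wings converge exponentially to half-planes parallel to $\{y=\mu x\}$.
\end{itemize}
We choose $\nu$ so that $\nu_x>0$ on the upper wing. Then $\nu_x<0$ on the lower wing. The functions $\nu_x,\nu_y$ lie in the kernel of $L = \Delta + |A|^2$. We fix smooth compactly supported functions $w_x,w_y$ on $\mathscr{S}$ that are dual to $\nu_x,\nu_y$ under the $L^2$ pairing, even in $\psi$, and odd under the point reflection.

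\begin{lemma}
\label{ground.state}
If $\mu$ is small, the top of the spectrum of $L$ on $L^2(\mathscr{S})$ is an eigenvalue $k_0^2$ with $0<k_0<1$.
\end{lemma}

\textbf{Proof.}
The essential spectrum is $(-\infty,0]$. Cutting off the constant function shows that the top of the spectrum is positive, so it is an eigenvalue.

For $\mu=0$, we have $\nu_x = \tanh y$, $\nu_y = \tanh x$, and $|A|^2 = 2 \, (1-\nu_x^2)(1-\nu_y^2)$. Since $x$ and $y$ are harmonic, the function $u = (\cosh x \, \cosh y)^{-2/3}$ satisfies
\begin{align*}
u^{-1} Lu &= \tfrac{2}{3} (1-\nu_x^2)(1-\nu_y^2) + \tfrac{4}{9} (\nu_x^2+\nu_y^2-4\nu_x^2\nu_y^2) \\
&= \tfrac{2}{3} - \tfrac{2}{9}(\nu_x^2+\nu_y^2) - \tfrac{10}{9} \nu_x^2\nu_y^2.
\end{align*}
Hence $k_0^2 \leq \frac{2}{3}$ in this case. As $\mu \to 0$, the metric and the function $|A|^2$ converge uniformly under suitable identifications. The assertion follows. \\

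\begin{lemma}
\label{coercive}
Let $k>k_0$. Consider the product of $\mathscr{S}$ with a circle of length $2\pi/k$, and let $\Omega$ be obtained by truncating its four wings at distances at least $R$ from the axis. Suppose that $u \in H^1(\Omega)$ is invariant under the simultaneous reflection of both circles, and that
\[\int_\Omega w_x \, u = \int_\Omega w_y \, u = \int_{\Omega \cap \{x^2+y^2 \leq R^2\}} |A|^2 \, u = 0.\]
If $R$ is large, then
\[\int_\Omega (|\nabla u|^2 - |A|^2 u^2) \geq c \int_\Omega (|\nabla u|^2 + |A|^2 u^2),\]
where $c$ is independent of $R$ and $\Omega$.
\end{lemma}

\textbf{Proof.}
Suppose not. We obtain a sequence with $R \to \infty$ for which the integral on the right equals $1$ and the integral on the left has a nonpositive limit. The integral of $u^2$ over the cross section of a wing grows at most linearly, while $|A|^2$ decays exponentially. Hence a subsequence converges weakly to a nonzero function $u$ on the complete product. This function satisfies the three orthogonality conditions and $\int (|\nabla u|^2 - |A|^2u^2) \leq 0$.

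We expand $u$ in a Fourier series along the second circle. On the nonconstant modes, the quadratic form is at least $(k^2-k_0^2) \int u^2$. As in \cite{Montiel-Ros}, the Gauss map identifies the constant mode with a function in $H^1(S^2)$ and the form with $\int_{S^2} (|\nabla u|^2 - 2u^2)$. This function has mean zero. Therefore $u$ is a linear combination of $\nu_x,\nu_y,\nu_\psi$. The symmetry and the orthogonality to $w_x,w_y$ now force $u=0$. This is a contradiction. \\

Fix a large number $R_0$ and a smooth function $\zeta$ with $\zeta=0$ on $(-\infty,R_0]$ and $\zeta=1$ on $[R_0+1,\infty)$. For $k \in [k_0,1)$, we define
\[e_\pm = (L-k^2) \big( \zeta(|y|) \, e^{k|y|} \, |\nu_x| \big)\]
on the upper and lower wing, respectively, and we extend these functions by zero. By (\ref{wave}), $e_\pm = O(e^{-(2-k)|y|})$. For $k>k_0$, let
\[v_\pm = (k^2-L)^{-1} e_\pm.\]
These functions are even in $\psi$. By the maximum principle on the wings, they decay exponentially, and so do their derivatives. The next estimate is the source of the attraction.

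\begin{proposition}
\label{resonance}
There are constants $k_* \in (k_0,1)$ and $c_1>0$ such that
\[\int_{\mathscr{S}} (a_+ e_+ + a_- e_-)(a_+ v_+ + a_- v_-) \geq \frac{c_1}{k^2-k_0^2} \, (a_++a_-)^2\]
for all $k \in (k_0,k_*]$ and all $a_\pm \geq 0$.
\end{proposition}

\textbf{Proof.}
Let $\phi>0$ be the normalized eigenfunction with eigenvalue $k_0^2$. It is invariant under the point reflection, so $\int \phi \, e_+ = \int \phi \, e_-$. By the spectral theorem, the left-hand side is at least
\[\frac{(a_++a_-)^2}{k^2-k_0^2} \, \Big( \int_{\mathscr{S}} \phi \, e_+ \Big)^2.\]
The last integral is continuous in $k$. It suffices to show that it is nonzero for $k=k_0$.

On the upper wing, let $\bar\phi(y) = \int \phi \, d\psi$. The coefficients of $L$ differ from those of the flat Laplacian by $O(e^{-2y})$. By the Harnack inequality and interior estimates, $\phi$ and its first two derivatives are bounded by $K\bar\phi$. Hence $\bar\phi'' = (k_0^2 + O(e^{-2y})) \, \bar\phi$. Since $\bar\phi$ is positive and square integrable, there is a number $\phi_\infty>0$ such that $e^{k_0y} \bar\phi \to \phi_\infty$ and $e^{k_0y} \bar\phi' \to -k_0\phi_\infty$. For $k=k_0$, Green's formula gives
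\[\int_{\mathscr{S}} \phi \, e_+ = \lim_{y \to \infty} e^{k_0y} \, (k_0 \bar\phi - \bar\phi') = 2k_0 \, \phi_\infty > 0.\]

\section{The approximate solutions}

We fix $B$ as in Proposition \ref{spine}. Near $\Theta$, we choose coordinates $(\bar x,\bar y)$ on the orbit space, centered at $\Theta$ and orthonormal there, such that $\bar x$ is the signed distance from $B$ and $r-r_0 = (\bar y - \mu \bar x)/\sqrt{1+\mu^2}$. We may assume that $|\mu| \leq 1/10$ and that Lemmas \ref{sheet} and \ref{ground.state} apply. We also fix $N \geq 2$ and $k \in (k_0,k_*]$.

Let $R_1,R_2$ be the values of $|z_1|,|z_2|$ on $\Theta$. Given a large integer $p$, let $\varepsilon = R_2/p$ and let $q$ be the integer part of $kR_1/\varepsilon$. We define
\[x = \bar x/\varepsilon, \qquad y = \bar y/\varepsilon, \qquad \alpha = q\theta_1+\theta_2, \qquad \beta = \theta_1+p\theta_2.\]
The kernel $\Gamma \subset \mathbb{T}^2$ of $(\alpha,\beta)$ is a group of order $pq-1$. We call an object \textit{symmetric} if it is invariant under $\Gamma$, $O(n-2)$, and conjugation. All functions below are symmetric.

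From now on, we use the metric $g = \varepsilon^{-2} g_{S^{n+1}}$. Near $\Theta$, it induces on the quotient by $\Gamma \times O(n-2)$ the metric
\begin{equation}
\label{metric}
g_0 + O(\varepsilon(1+|x|+|y|)), \qquad g_0 = dx^2+dy^2+k^{-2} d\alpha^2 + d\beta^2,
\end{equation}
with corresponding estimates for the derivatives. We divide all volumes and integrals by $|\Gamma|$ times the volume of an $O(n-2)$-orbit in $\Theta$. Near $\Theta$, they then agree with those in the flat model up to the relative error in (\ref{metric}). The normalized volume of a hypersurface is $\kappa\varepsilon^{-1}$ times its volume in the unit sphere, where $\kappa$ has a positive limit as $p \to \infty$. The forms $Q_B$ and $Q_C$ continue to refer to the unit sphere.

Let $D = \log^2(1/\varepsilon)$, and define $\ell$ by $e^{-2k\ell} = \varepsilon D^3$. Thus $\ell$ is comparable to $D^{1/2}$. Our parameter space is
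\[\mathscr{K} = \{h \in \mathbb{R}^N: |h_i| \leq D \text{ and } h_{i+1}-h_i \geq \ell\}.\]
We write $O_*(t)$ for a quantity bounded by $K D^K t$, where $K$ is independent of $p$ and $h$. We put $a_i = e^{-k(h_{i+1}-h_i)}$ for $1 \leq i<N$, and $a_N=0$. Then $a_i = O_*(\varepsilon^{1/2})$.

Let $(k_i,\psi_i) = (k,\alpha)$ for odd $i$ and $(k_i,\psi_i) = (1,\beta)$ for even $i$. The towers
\[\mathscr{S}_i = \{(x,y,\alpha,\beta): (k_i(x-x_i), \, k_i(y-h_i), \, \psi_i) \in \mathscr{S}\}\]
are minimal with respect to $g_0$. We require that $x_i + m/k_i = x_{i+1} - m/k_{i+1}$, so that wings which face each other have the same asymptotic plane. Let $x_- = x_1-m/k_1$ and $x_+ = x_N+m/k_N$. Since $B$ is nondegenerate, there are invariant Jacobi fields $J_\pm$ on $B_\pm$ whose values on $\Theta$ differ by $x_+-x_-$. We fix $x_1$ so that $J_\pm = x_\pm$ on $\Theta$. The numbers $x_i$ do not depend on $p$ or $h$.

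Let $\omega_i(t) = k_i^{-1} \omega(k_i t,\psi_i)$. We assemble a hypersurface $M_h$ from the following pieces.
\begin{itemize}
\item The \textit{core} of $\mathscr{S}_i$ is the compact part that remains when its wings are cut at $|y-h_i| = R_0$ and at $|x-x_i| = R_0$.
\item For $h_i+R_0 \leq y \leq h_{i+1}-R_0$, we join consecutive cores by the graph
\begin{equation}
\label{bridge}
x = x_i + m/k_i + \zeta(h_{i+1}-y) \, \omega_i(y-h_i) - \zeta(y-h_i) \, \omega_{i+1}(h_{i+1}-y).
\end{equation}
\item On the other $2N+2$ wings, we cut off the exponentially decaying term between the distances $D$ and $2D$ from the core. Beyond this, the lowest and the highest wing are normal graphs of constant height $x_\pm$ over $B_\pm$. The lateral wings of $\mathscr{S}_i$ are normal graphs over $C_\pm$ of constant height $h_i^\pm = h_i/\sqrt{1+\mu^2} + O(1)$.
\item Between the distances $5D$ and $6D$ from $\Theta$, we interpolate from these constants to $J_\pm$ and $h_i^\pm P$, respectively. We continue with the normal graphs of these functions over the rest of $B_\pm$ and $C_\pm$.
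\end{itemize}
Since $P \geq 1$, the hypersurface $M_h$ is closed, embedded, and symmetric if $p$ is large. We refer to the $2N+2$ graphs over the points at distance at least $8D$ from $\Theta$ as the \textit{long wings}. We denote the rest of $M_h$ by $M^0$. When we identify functions on a part of $M_h$ with functions on $\mathscr{S}_i$, $B$, or $C$, we treat them as normal vector fields; this accounts for the choice of normal.

\begin{proposition}
\label{topology}
The hypersurface $M_h$ is diffeomorphic to $S^1 \times S^{n-1}$.
\end{proposition}

\textbf{Proof.}
The highest wing is $\mathbb{T}^2 \times \mathbb{D}^{n-2}$, where $\mathbb{D}$ denotes a disk. Its complement is $V \times S^{n-3}$ for a compact three-manifold $V$. We identify the cross section of each wing of $V$ with $\mathbb{T}^2$ by means of $(\theta_1,\theta_2)$. Let $\gamma_1,\gamma_2$ be the two coordinate circles. The lowest wing $V_0$ is a solid torus with meridian $\gamma_2$. The two lateral wings of each tower are solid tori with meridians $\gamma_1$ and $\gamma_2$.

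Let $V_i$ be the union of $V_{i-1}$ with the $i$-th tower and its lateral wings. We claim that $V_i$ is a solid torus, with meridian $\gamma_1$ for odd $i$ and $\gamma_2$ for even $i$. Suppose that this holds for $V_{i-1}$. Let $\gamma$ be its meridian, and let $\gamma'$ be the other coordinate circle. By our choice of $\alpha$ and $\beta$, the character $\psi_i$ restricts to an isomorphism on $\gamma$. Hence $\mathbb{T}^2 = \gamma \times \ker\psi_i$. The $i$-th core is therefore the product of a four-holed sphere with the circle $\ker\psi_i$, and each boundary circle of the four-holed sphere represents $\gamma$.

We attach $V_{i-1}$ and the lateral wing with meridian $\gamma$. This closes two of the holes and gives the product of an annulus with $\ker\psi_i$. On the oriented boundary of the four-holed sphere, the degree of $\psi_i$ alternates between $+1$ and $-1$ as we go around the four wings. The two remaining holes belong to adjacent wings. Thus the corresponding copies of $\gamma$ are homologous in the annulus, and the product structure is compatible with our identifications of the two boundary tori. Attaching the other lateral wing gives a solid torus with meridian $\gamma'$. This proves the claim.

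We conclude that $M_h$ is diffeomorphic to
\[S^1 \times \big( (\mathbb{D}^2 \times S^{n-3}) \cup (S^1 \times \mathbb{D}^{n-2}) \big)\]
with the standard gluing. This is $S^1 \times S^{n-1}$. \\

Let $\varrho$ be a smoothing of $\max\{1, \text{\rm dist}_g(\cdot,\Theta) - 10D\}$. Then $\varrho \leq K/\varepsilon$, and $M_h$ has uniformly bounded geometry with respect to $\hat g = \varrho^{-2} g$. We use the norms
\[\|u\|_2 = \|\varrho^{-1/2} u\|_{C^{2,1/2}(M_h,\hat g)}, \qquad \|f\|_0 = \|\varrho^{3/2} f\|_{C^{0,1/2}(M_h,\hat g)}.\]
Let $\chi_j(x,y)$ be a cutoff function which equals $1$ within distance $\ell/4$ of $(x_j,h_j)$ and vanishes beyond distance $\ell/3$. On its support, we identify $M_h$ with $\mathscr{S}_j$. We define
\begin{align*}
E &= \frac{c_0}{k} \, \cos\alpha \sum_{j \text{ even}} \chi_j \, (a_j e_+ + a_{j-1} e_-), \\
v &= -\frac{c_0}{k} \, \cos\alpha \sum_{j \text{ even}} \chi_j \, (a_j v_+ + a_{j-1} v_-),
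\end{align*}
where the $j$-th term is a function on $\mathscr{S}_j$. Let $H$ be the mean curvature of $M_h$, with the sign for which the first variation of the volume is $\int Hu$.

\begin{proposition}
\label{mean.curvature}
There is a number $\sigma \in (0,1/4)$, independent of $p$ and $h$, such that $\|H-E\|_0 = O_*(\varepsilon^{1/2+\sigma})$.
\end{proposition}

\textbf{Proof.}
The long wings are graphs of Jacobi fields, so $H = O_*(\varepsilon^3)$ there. On $M^0$, we may replace $g$ by $g_0$ at the cost of an error $O_*(\varepsilon)$. The cutoffs on the outer wings contribute $O_*(\varepsilon)$ as well.

It remains to consider a graph (\ref{bridge}). Let $d = h_{i+1}-h_i$ and $a = a_i = e^{-kd}$. Let $j \in \{i,i+1\}$ be the even index, and let $t = |y-h_j|$. Denote by $w'$ and $w''$ the terms in (\ref{bridge}) that come from the odd and the even tower, respectively. Then $w' = O(e^{-k(d-t)})$ and $w'' = O(e^{-t})$. By (\ref{wave}),
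\[w' = \zeta(t) \, w^0 + O(e^{-2k(d-t)}), \qquad w^0 = \mp \frac{c_0}{k} \, a \, e^{kt} \cos\alpha,\]
where the upper sign applies on the upper wing of $\mathscr{S}_j$. The function $w^0$ is harmonic.

The minimal surface operator $\mathscr{M}$ is the sum of $\Delta$ and terms of at least cubic order. Where both cutoff functions equal $1$, we have $\mathscr{M}(w') = \mathscr{M}(w'') = 0$, and therefore
\begin{align*}
\mathscr{M}(w'+w'') &= (\mathscr{M}'(w'') - \Delta) \, w' + O(e^{-2k(d-t)-t}) \\
&= \mathscr{M}'(w'') \, w^0 + O(e^{-2k(d-t)-t}).
\end{align*}
Where $w'$ is cut off, we obtain $\mathscr{M}'(w'')(\zeta w^0) + O(a^2)$. Where $w''$ is cut off, we obtain $O(e^{-d})$. All these errors are $O(a^2+e^{-d}) = O_*(\varepsilon + \varepsilon^{1/(2k)})$, and the same holds for their derivatives. Recall that $k<1$.

The main term is the linearized mean curvature of $\mathscr{S}_j$ in the direction $\zeta w^0 \partial_x$. On either wing, the normal component of this vector field is $-\frac{c_0}{k} \, a \, \zeta \, e^{kt} \, |\nu_x| \cos\alpha$. The Jacobi operator of $\mathscr{S}_j$ acts as $L-k^2$ on multiples of $\cos\alpha$. Hence the contribution to $H$ is $\frac{c_0}{k} \, a \, e_\pm \cos\alpha$. Since $e_\pm$ decays exponentially, we may insert $\chi_j$. \\

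\begin{proposition}
\label{volume}
Let $b = -\kappa \, Q_C(P)/(2+2\mu^2) > 0$. There is a number $\mathscr{V}_\varepsilon$, independent of $h$, such that
\[\big| \text{\rm vol}(M_h) - \mathscr{V}_\varepsilon + b \, \varepsilon \, |h|^2 \big| \leq K_0 \sum_i a_i^2 + O(\varepsilon D).\]
The constant $K_0$ is independent of $k \in (k_0,k_*]$.
\end{proposition}

\textbf{Proof.}
Outside the cores, $M_h$ is a union of normal graphs over $B$ and over $N$ copies of $C$, from which bands of bounded width have been removed. By (\ref{metric}), the volume of each core and each band is independent of $h$ up to $O(\varepsilon D)$. It remains to compute the excess volume of the graphs.

Since $B$ and $C$ are minimal, the constant heights on $M^0$ contribute $O_*(\varepsilon^2)$, and so does the interpolation. By the second variation formula, the long wings contribute
\[\frac{\kappa\varepsilon}{2} \sum_{i,\pm} (h_i^\pm)^2 \, Q_{C_\pm}(P) + O(\varepsilon) = -b \, \varepsilon \, |h|^2 + O(\varepsilon D).\]
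The contribution of the exponentially decaying terms can be computed with $g_0$, up to an error $O(\varepsilon D)$. Each of them, taken alone on its complete wing, contributes a constant. The cutoffs in (\ref{bridge}) change these constants by $O(a_i^2)$. The other cutoffs change them by $O(e^{-cD})$.

Finally, we estimate the cross term in (\ref{bridge}). We use the notation of the previous proof. Let $W(\xi) = \sqrt{1+|\xi|^2}-1$, $\xi = \nabla w'$, and $\eta = \nabla w''$. By Taylor's theorem,
\[W(\xi+\eta) - W(\xi) - W(\eta) = \xi \cdot \nabla W(\eta) + \eta \cdot \nabla W(\xi) - \xi \cdot \eta + O(|\xi|^2 |\eta|^2).\]
For fixed $t$, the vector $\xi$ depends only on $\alpha$, and $\eta$ depends only on $\beta$. By (\ref{wave}), the averages of $\xi$ and $\nabla W(\xi)$ are $O(e^{-2k(d-t)})$, and those of $\eta$ and $\nabla W(\eta)$ are $O(e^{-2t})$. Hence the cross term is at most
\[K \int_0^d e^{-2k(d-t)-2t} \, dt \leq \frac{K a^2}{1-k_*}.\]
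The constants that multiply $a_i^2$ are uniform for $k \in [k_0,k_*]$.

\section{Lyapunov-Schmidt reduction}

Fix a smooth $G$-invariant vector field $Y$ on the unit sphere which is tangent to $C$ and whose normal component $Y^\perp$ along $B$ equals $1$ on $\Theta$. Let $\Phi_\xi$ be its flow at time $\varepsilon\xi$. Given $U = (\xi,u)$, where $\xi \in \mathbb{R}$ and $u$ is a function on $M_h$, let $M_h(U)$ be the image under $\Phi_\xi$ of the normal graph of $u$. We put
\[\mathscr{A}(U) = \text{\rm vol}(M_h(U)), \qquad \mathscr{Q} = \mathscr{A}''(0).\]
We define $\Lambda_0(u) = \int_{\mathscr{S}_1} w_x \, u$ and $\Lambda_i(u) = \int_{\mathscr{S}_i} w_y \, u$ for $1 \leq i \leq N$. These integrals are taken with respect to $g_0$. They involve only the cores if $R_0$ is large.

Let $\mathscr{X}$ be the space of pairs $U = (\xi,u)$ with $\Lambda_0(u) = \dots = \Lambda_N(u) = 0$, equipped with the norm
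\[\|U\| = \varepsilon^{1/2} |\xi| + \|u\|_2.\]
Let $\mathscr{Y}$ be the space of functionals on $\mathscr{X}$ of the form $U \mapsto \tau\xi + \int fu$. Its norm is the infimum of $\varepsilon^{-1/2}|\tau| + \|f\|_0$ over all such representations. Since $\int \varrho^{-1} = O_*(1)$, the pairing of $\mathscr{Y}$ with $\mathscr{X}$ has norm $O_*(1)$.

The volume element of $M_h(U)$ is a smooth function of $\varepsilon\xi$, $u/\varrho$, and $\nabla u$, with bounds that are uniform with respect to $\hat g$. Each of these three quantities is $O(\varrho^{-1/2} \|U\|)$. It follows that $\mathscr{A}'$ is a smooth map from the ball $\{\|U\| \leq \varepsilon^{1/4}\}$ to $\mathscr{Y}$, and that on this ball
\begin{equation}
\label{nonlinear}
\|\mathscr{A}'''\|_{\mathscr{X} \times \mathscr{X} \to \mathscr{Y}} = O_*(1).
\end{equation}
Indeed, on unit vectors, $\mathscr{A}'''$ has components $f = O(\varrho^{-2})$ and $\tau = O(\varepsilon \int \varrho^{-1})$.

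We will use two observations about $\mathscr{Q}$. First, on $M^0$, the terms that involve $\xi$ have coefficients $O_*(\varepsilon)$, and $O_*(\varepsilon^2)$ in the case of $\xi^2$. Second, in the unit sphere, the long wings are $O_*(\varepsilon)$-close to parts of $B$ and $C$, together with all derivatives. On a closed minimal hypersurface, the second variation depends only on the normal velocity. Suppose that $u$ is $G$-invariant and vanishes on $M^0$, so that it defines functions $u_B$ on $B$ and $u_1,\dots,u_N$ on $C$. Then
\begin{equation}
\label{outer}
\mathscr{Q}(U,U) = \kappa\varepsilon \, \Big( Q_B(u_B+\xi Y^\perp) + \sum_i Q_C(u_i) \Big) + O_*(\varepsilon) \, |U|^2,
\end{equation}
where
\[|U|^2 = \varepsilon\xi^2 + \int_{M_h} |\nabla u|^2 + \int_{M^0} u^2.\]

Let $f$ be a continuous invariant function on $B$ that is smooth on $B_\pm$. We define $U_f = (\xi,u) \in \mathscr{X}$ as follows. We take $\xi = f|_\Theta$. On the long wings over $B$, we take $u = f - \xi Y^\perp$, cut off between the distances $8D$ and $9D$ from $\Theta$. Elsewhere, we take $u=0$. Since $f-\xi Y^\perp$ vanishes on $\Theta$, it is $O_*(\varepsilon)$ where it is cut off.

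\begin{proposition}
\label{linear}
If $p$ is large, then $\mathscr{Q}: \mathscr{X} \to \mathscr{Y}$ is invertible, and its inverse has norm $O_*(1)$.
\end{proposition}

\textbf{Proof.}
Let $\mathscr{H}$ be the completion of $\mathscr{X}$ with respect to $|U|$. Let $\iota$ be the index of $Q_B$ on invariant functions. We will find a subspace of $\mathscr{H}$ of dimension $N+\iota$ on which $\mathscr{Q}(U,U) \leq -c \, |U|^2$, and a subspace of codimension at most $N+\iota$ on which $\mathscr{Q}(U,U) \geq D^{-K} |U|^2$.

For the first subspace, we place on each tower a fixed compactly supported function with negative second variation. We can take it even under the point reflection, so that it satisfies the constraints. We add the elements $U_f$, where $f$ ranges over the negative eigenspaces of $Q_B$. The required estimate follows from (\ref{outer}).

To define the second subspace, we split $u$ on each long wing as $u = u^\circ + \bar u + u'$. Here $u^\circ$ is a constant, $\bar u$ is $G$-invariant and vanishes on the boundary of the wing, and $u'$ has mean zero on every orbit. We extend $\bar u$ by zero. We require that $\bar u_B + \xi Y^\perp$ is orthogonal to the negative eigenspaces of $Q_B$. We also require that $\int |A|^2 u = 0$ over the part of $\mathscr{S}_i$ within distance $\ell/3$ of its axis, for each $i$. These are $N+\iota$ conditions.

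We first estimate the contribution of $M^0$. We cut $M^0$ halfway between consecutive cores. The $i$-th piece is $O_*(\varepsilon^{1/4})$-close to a truncated tower $\Omega_i \subset \mathscr{S}_i$. On $\Omega_i$, we write $u = t_i \nu_x + \tilde u_i$, where $\tilde u_i$ is orthogonal to $w_x$. Lemma \ref{coercive} applies to $\tilde u_i$. For odd $i$, we rescale and use it with $1/k$ in place of $k$. Since $\nu_x$ is a Jacobi field with exponentially decaying gradient, the terms that involve $t_i$ reduce to boundary terms with coefficients $O(e^{-c\ell})$.

The wings of $\Omega_i$ have length $O(D)$, so the right-hand side in Lemma \ref{coercive} controls $D^{-K} \|\tilde u_i\|_{H^1}^2$. Moreover, $t_1=0$. Comparing the traces of $u$ on the two sides of a cut, we obtain
\[|t_{i+1}| \leq K \, (|t_i| + \|\tilde u_i\|_{H^1} + \|\tilde u_{i+1}\|_{H^1}).\]
Hence the contribution of $M^0$ is at least
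\[D^{-K} \|u\|_{H^1(M^0)}^2 - O_*(\varepsilon^{1/2}) \, |U|^2.\]

On the long wings, the form is $G$-invariant, so $u'$ decouples from the other terms. A nontrivial character of $\mathbb{T}^2$ that is trivial on $\Gamma$ has frequency at least $c/\varepsilon$. Hence $\int |\nabla u'|^2 \geq c \int (u')^2$. The potential is $O(\varepsilon^2)$, so $u'$ contributes at least $\frac{1}{2} \int |\nabla u'|^2$.

By the trace inequality, $|u^\circ| \leq K|U|$. The wings have volume $O(1/\varepsilon)$, so the terms that involve $u^\circ$ are $O(\varepsilon^{1/2}) \, |U|^2$. For $(\xi,\bar u)$, we use (\ref{outer}), the strict stability of $C_\pm$, and the nondegeneracy of $B$. As $\xi$ is the value of $\bar u_B + \xi Y^\perp$ on $\Theta$, this part contributes at least $c \, (\varepsilon\xi^2 + \int |\nabla \bar u|^2)$. Adding these estimates gives $\mathscr{Q}(U,U) \geq D^{-K} |U|^2$.

By the min-max principle, $\mathscr{Q}: \mathscr{H} \to \mathscr{H}^*$ has an inverse of norm $O_*(1)$. Hardy's inequality on the wings gives
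\begin{equation}
\label{hardy}
\int_{M_h} \varrho^{-2} u^2 = O_*(1) \, |U|^2.
\end{equation}
Consequently, the inclusion $\mathscr{Y} \subset \mathscr{H}^*$ has norm $O_*(1)$. For a right-hand side of norm $1$ in $\mathscr{Y}$, we thus obtain a unique weak solution with $|U| = O_*(1)$.

The function $u$ satisfies a linear elliptic equation whose source has three parts. The first is the given function $f$. The second comes from $\xi$ and is $O(\varepsilon|\xi|/\varrho)$. The third is a combination of the functions $w_x,w_y$; testing with compactly supported functions shows that its coefficients are $O_*(1)$. Hence the source is $O_*(1)$ in the norm $\|\cdot\|_0$.

The union of the symmetric images of a unit ball for $\hat g$ has normalized volume at least $c\varrho$. By (\ref{hardy}), the average of $u^2$ over such a ball is $O_*(\varrho)$. Interior Schauder estimates for $\hat g$ now give $\|u\|_2 = O_*(1)$. \\

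\begin{proposition}
\label{reduction}
Suppose that $p$ is large. For every $h \in \mathscr{K}$, the functional $\mathscr{A}$ has a unique critical point $U_h$ in $\{U \in \mathscr{X}: \|U\| \leq \varepsilon^{1/4}\}$. It depends smoothly on $h$ and satisfies $\|U_h\| = O_*(\varepsilon^{1/2})$. The hypersurface $\Sigma_h = M_h(U_h)$ is embedded, and its volume $F(h)$ satisfies
\[F(h) = \text{\rm vol}(M_h) + \frac{1}{2} \int_{M_h} E \, v + O(\varepsilon).\]
\end{proposition}

\textbf{Proof.}
We have $\mathscr{A}'(0) \, U = \tau_0 \, \xi + \int Hu$, where $\tau_0 = \varepsilon \int_{M_h} \text{\rm div}_{M_h} Y$. We claim that $\tau_0 = O(\varepsilon)$.

To see this, we compare $M_h$ with the union of $B$ and $N$ closed graphs over $C$, which are defined like the lateral wings but with $h_i/\sqrt{1+\mu^2}$ in place of $h_i^\pm$. In the unit sphere, $\text{\rm div} \, Y$ is a fixed smooth function of the point and the tangent plane. Away from the cores, the points and tangent planes of the two configurations differ there by $O(\varepsilon)$, apart from terms that decay exponentially with the $g$-distance from the cores. Hence the two integrals of $\text{\rm div} \, Y$ differ by $O(1)$. The integral over $B$ vanishes. For each of the closed graphs, both $\int |H|$ and the normal component of $Y$ are $O(\varepsilon D)$ in the unit sphere, so its contribution to $\tau_0$ is $O_*(\varepsilon^2)$. This proves the claim.

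Since $B$ is nondegenerate, there is an invariant function $f$ on $B$ such that $Q_B(f,\varphi) = \varphi|_\Theta$ for all invariant $\varphi$. It is a Jacobi field on $B_\pm$. We have $\|U_f\| = O_*(\varepsilon^{1/2})$. The two observations before (\ref{outer}) show that $\mathscr{Q}(U_f,\cdot)$ differs from the functional $U \mapsto \kappa\varepsilon\xi$ by $O_*(\varepsilon)$ in $\mathscr{Y}$.

The pair $(0,v)$ lies in $\mathscr{X}$, because $v$ is a multiple of $\cos\alpha$ on the even cores and vanishes on the odd ones. By the definition of $v_\pm$ and their exponential decay, $\mathscr{Q}((0,v),\cdot)$ differs from $U \mapsto -\int Eu$ by $O_*(\varepsilon^{1/2+\sigma})$, after we decrease $\sigma$ if necessary. Let
\[U^0 = (0,v) - \frac{\tau_0}{\kappa\varepsilon} \, U_f.\]
Then $\|U^0\| = O_*(\varepsilon^{1/2})$. By Proposition \ref{mean.curvature} and (\ref{nonlinear}), $\mathscr{A}'(U^0) = O_*(\varepsilon^{1/2+\sigma})$ in $\mathscr{Y}$. Proposition \ref{linear} and the contraction mapping principle give a unique critical point $U_h = (\xi_h,u_h)$, and
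\begin{equation}
\label{remainder}
\|U_h - U^0\| = O_*(\varepsilon^{1/2+\sigma}).
\end{equation}
For nearby values of $h$, we identify the hypersurfaces $M_h$ by symmetric diffeomorphisms that are translations on the cores. The constraints are then independent of $h$, and smooth dependence follows from the implicit function theorem.

We have $|u_h|/\varrho + |\nabla u_h| = o(1)$ everywhere. On the long wings over $C$, the function component of $U^0$ vanishes, so (\ref{remainder}) gives $|u_h| = O_*(\varepsilon^\sigma)$ there. These wings are at distance at least $c\ell$ from each other. The long wings over $B$ have embedded normal neighborhoods of radius $c\varrho$. Hence the graph of $u_h$ is embedded, and so is $\Sigma_h$.

Finally, Taylor's theorem, (\ref{nonlinear}), and (\ref{remainder}) imply that
\[F(h) = \mathscr{A}(0) + \tfrac{1}{2} \, \mathscr{A}'(0) \, U^0 + O_*(\varepsilon^{1+\sigma}).\]
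Here $\mathscr{A}'(0) \, U_f = O(\varepsilon)$ and $\mathscr{A}'(0) \, (0,v) = \int Ev + O_*(\varepsilon^{1+\sigma})$. This gives the expansion. \\

\begin{proposition}
\label{critical}
Suppose that $p$ is large. If $h$ is an interior critical point of $F$, then $\Sigma_h$ is a smooth minimal hypersurface.
\end{proposition}

\textbf{Proof.}
There are numbers $\lambda_0,\dots,\lambda_N$ such that $\mathscr{A}'(U_h)(\xi,u) = \sum_i \lambda_i \Lambda_i(u)$ for all symmetric pairs $(\xi,u)$. A symmetric vector field $Z$ along $\Sigma_h$ agrees, up to a tangential field, with the variation induced by a pair $(0,u_Z)$. The first variation of the volume along $Z$ is thus $\sum_i \lambda_i \Lambda_i(u_Z)$.

Let $Z$ be obtained by varying $h_j$ with $U_h$ held fixed. Since $U_h$ is critical and the constraints do not depend on $h$, the first variation along $Z$ equals $\partial F/\partial h_j = 0$. We have $u_Z = \nu_y + o(1)$ on the $j$-th core and $u_Z=0$ on the other cores. Hence $|\lambda_j| \leq o(1) \, |\lambda_0|$ for $1 \leq j \leq N$.

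The first variation along $Z = \varepsilon Y$ equals $\partial_\xi \mathscr{A}(U_h) = 0$. In this case, $u_Z = \nu_x + \mu\nu_y + o(1)$ on every core. Hence $|\lambda_0| \leq K \sum_{j \geq 1} |\lambda_j|$.

It follows that all the $\lambda_i$ vanish. The mean curvature of $\Sigma_h$ is a symmetric function, so it vanishes too. Smoothness follows from elliptic regularity.

\section{Proof of Theorem \ref{thm2}}

We first choose $k$. The functions $e_\pm$ and $v_\pm$ decay exponentially, and the $\alpha$-circle has length $2\pi/k$. Therefore
\[\frac{1}{2} \int_{M_h} E \, v = -\frac{\pi c_0^2}{2k^3} \sum_{j \text{ even}} \int_{\mathscr{S}} (a_j e_+ + a_{j-1} e_-)(a_j v_+ + a_{j-1} v_-) + o(\varepsilon).\]
Each $a_i$ occurs in this sum. By Proposition \ref{resonance}, the main term is at most
\[-\frac{\pi c_0^2 \, c_1}{2 \, (k^2-k_0^2)} \sum_i a_i^2.\]
The constants $c_0$, $c_1$, and $K_0$ do not depend on $k$. We fix $k$ so close to $k_0$ that
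\[\frac{\pi c_0^2 \, c_1}{2 \, (k^2-k_0^2)} \geq K_0+1.\]
Propositions \ref{volume} and \ref{reduction} now give
\begin{equation}
\label{expansion}
-K \sum_i a_i^2 - K\varepsilon D \leq F(h) - \mathscr{V}_\varepsilon + b \, \varepsilon \, |h|^2 \leq -\sum_i a_i^2 + K\varepsilon D
\end{equation}
for all $h \in \mathscr{K}$ and all large $p$. By Lemma \ref{sheet}, $b$ has a positive limit as $p \to \infty$.

The point $h^*$ with $h_i^* = 2i\ell$ lies in the interior of $\mathscr{K}$. There, $|h^*|^2 = O(D)$ and $a_i^2 \leq \varepsilon^2 D^6$. Hence (\ref{expansion}) implies that
\[F(h^*) \geq \mathscr{V}_\varepsilon - K\varepsilon D.\]
At a boundary point of $\mathscr{K}$, we have $|h_i| = D$ or $a_i^2 = \varepsilon D^3$ for some $i$. In either case,
\[F(h) \leq \mathscr{V}_\varepsilon - c \, \varepsilon D^2.\]
If $p$ is large, $F$ therefore attains its maximum at an interior point $h$ of $\mathscr{K}$. By Propositions \ref{topology}, \ref{reduction}, and \ref{critical}, $\Sigma_h$ is an embedded minimal hypersurface that is diffeomorphic to $S^1 \times S^{n-1}$.

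We now let $p \to \infty$ and return to the unit sphere. The part of $\Sigma_h$ that corresponds to $M^0$ has volume $O(\varepsilon D)$. The remaining part converges in $C^1$, away from $\Theta$, to one copy of $B$ and $N$ copies of $C$, and its slopes tend to zero uniformly. Hence $\Sigma_h$ converges to $B + N \, C$ in the sense of varifolds. This proves Theorem \ref{thm2}. The volumes converge to $|B| + N \, |C|$, and $N$ is arbitrary, so Theorem \ref{thm1} follows.

\end{document}
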